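\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{enumerate}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[The frog model on general graphs]{Recurrence and transience\\ for the frog model on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the frog model, random walkers wake the sleeping walkers they come across. Hoffman, Johnson, and Junge proved that one frog per site gives recurrence on the binary tree. We prove that it gives recurrence on every infinite connected graph of maximum degree three. We also show that the least number of frogs per site giving recurrence on every graph of maximum degree~$\Delta$ is $\Delta/e+O(\sqrt\Delta)$, and that regular trees need at least $\Delta/e-2$. Trees are therefore asymptotically the most transient graphs of their degree. The upper bound holds for walks with arbitrary bounded conductances.

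The recurrence proofs use no symmetry, recursion, or isoperimetry. We pay a reward for edges that no frog crosses, choose the set of edges with the largest expected payoff, and show that it does no better than the empty set.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an infinite, connected, locally finite simple graph with vertex set $V$ and root~$o$. All graphs in this paper are of this kind. Place $\eta(x)\geq1$ particles, called frogs, at each vertex~$x$. The frogs at the root start out awake and the others asleep. Awake frogs perform independent simple random walks, and a frog that visits a vertex wakes everyone sleeping there. This is the \emph{frog model}. A realization is \emph{recurrent} if the root receives infinitely many visits and \emph{transient} otherwise.

The model is recurrent on $\ZZ^d$ in every dimension \cite{TW}. On the rooted $d$-ary tree $\TT_d$, frogs escape quickly and the answer depends on the degree. With one frog per site, Hoffman, Johnson, and Junge proved recurrence for $d=2$ and transience for $d\geq5$ \cite{HJJ1}. Their recurrence proof relies on the self-similarity of the tree and the independence of its branches. This leaves open whether recurrence is a consequence of that structure or simply of the low degree.

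We show that low degree is enough. One frog per site gives recurrence on every graph whose degrees are at most three, whatever its geometry. For large degrees we find the asymptotically optimal statement of this kind: the threshold is $1/e$ frogs per unit of degree.

\subsection*{Background on the frog model}

The recurrence problem on trees was posed in \cite{AMP}. After \cite{HJJ1}, Rosenberg proved that the one-per-site model is recurrent on the tree whose vertices alternately have three and two children \cite{Ros}. The case of $\TT_3$ is conjectured in \cite{HJJ1} to be recurrent, and that of $\TT_4$ to be transient.

More is known when the density can be raised. With independent Poisson numbers of frogs, the model on $\TT_d$ passes from transience to recurrence at a critical mean $\mu_c(d)$ \cite{HJJ2}. Johnson and Junge showed that $0.24d\leq\mu_c(d)\leq2.28d$ for large~$d$ \cite{JJ1}, and that the threshold for deterministic numbers of frogs is also of order~$d$ \cite{JJ2}. Michelen and Rosenberg established a recurrent phase on a class of Galton--Watson trees \cite{MR1} and on all nonamenable trees of bounded degree \cite{MR2}. The second of these papers is the closest predecessor of this one.

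All of these proofs use the absence of cycles. Hermon conjectured that the Poisson model has both phases on every nonamenable graph of bounded degree \cite{Her}, and a question about recurrent phases on nonamenable transitive graphs is raised again in \cite{ARHS}. Transience at low density follows from comparison with a branching random walk. We know of no earlier proof of recurrence on general graphs of bounded degree, for any fixed number of frogs per site.

\subsection*{Statement and discussion of results}

Our first theorem contains the recurrence theorem of \cite{HJJ1} as a special case.

\begin{thm}\label{thm:small}
Let $\Delta\geq3$. The frog model with $\Delta-2$ frogs per site is almost surely recurrent on every graph of maximum degree at most~$\Delta$. In particular, the model with one frog per site is almost surely recurrent on every graph of maximum degree at most three.
\end{thm}

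For instance, one frog per site suffices on every cubic Cayley graph, on every tiling of the hyperbolic plane with three faces at each vertex, and on every infinite subtree of the binary tree. The degree restriction cannot be dropped, as $\TT_5$ shows.

Adding frogs only adds visits to the root. So let $\eta_*(\Delta)$ be the least number of frogs per site that gives almost sure recurrence on all graphs of maximum degree at most~$\Delta$. Theorem~\ref{thm:small} says that $\eta_*(3)=1$. Our second theorem shows that $\eta_*(\Delta)=\Delta/e+O(\sqrt\Delta)$.

\begin{thm}\label{thm:sharp}
Consider the frog model with $\eta$ frogs per site.
\begin{enumerate}[(i)]
\item If $\eta\geq\Delta/e+2\sqrt{\Delta/e}+2$, it is almost surely recurrent on every graph of maximum degree at most~$\Delta$.\label{part:rec}
\item If $\Delta\geq12$ and $\eta\leq\Delta/e-2$, it is almost surely transient on $\TT_{\Delta-1}$, which has maximum degree~$\Delta$.\label{part:trans}
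\end{enumerate}
\end{thm}

Thus no graph of large degree needs substantially more frogs than the regular tree. The theorem also identifies the threshold on $\TT_d$ itself as $d/e+O(\sqrt d)$.

A heuristic calculation explains the constant. Suppose that $d$ is large and that each edge out of a visited vertex of $\TT_d$ is crossed $s$ times on average. A fraction $1-e^{-s}$ of the children are then visited, and each of them sends back about $s$ frogs. Counting arrivals and departures gives $sd=\eta+(1-e^{-s})sd$, that is, $\eta/d=se^{-s}$. A finite solution exists only if $\eta/d\leq1/e$.

Part~(\ref{part:rec}) follows from a result that allows unbounded degrees and weighted edges. A \emph{network} is a graph with a conductance $c_{xy}=c_{yx}>0$ on each edge. Write $c(x)=\sum_yc_{xy}$. Frogs on a network step from $x$ to $y$ with probability $c_{xy}/c(x)$. Give each edge the length $1/c_{xy}$, and call the network \emph{complete} if all balls in the resulting path metric are finite. Every network with bounded conductances is complete, with no lower bound on the conductances required. For real $k>1$, put
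\[
\gamma_k=(1-1/k)^{k-1},
\]
which decreases to $1/e$ as $k\to\infty$.

\begin{thm}\label{thm:network}
Let $k>1$ and $\delta>0$. On any complete network, the frog model is almost surely recurrent if
\[
\eta(x)\geq2k+(\gamma_k+\delta)\deg(x)\qquad\text{for all }x\in V.
\]
\end{thm}

Here $\deg(x)$ is the number of neighbors of $x$, so the condition does not involve the conductances. Remark~\ref{rem:complete} shows that completeness is the right hypothesis.

Both recurrence proofs follow the same plan. Let $A$ be the set of vertices that are ever visited. We want to show that $A$ has no boundary. If a set $E$ of edges is never crossed, then every frog starting in $A$ has avoided it, which is costly when $A$ is large near~$E$. The difficulty is that conditioning on $E$ being uncrossed may make $A$ small. We get around this by choosing $E$ to maximize a rewarded probability. At the maximum, forbidding one more edge does not pay. This tells us that under the associated tilted measure, the set $A$ rarely stops at any other edge. So $A$ is large after all, and the cost of avoiding $E$ exceeds the reward.

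The idea of bounding the chance that activation stops at an edge, and converting this bound into frogs that return, appears for trees in \cite{MR2}. It descends from the bootstrap of \cite{HJJ1}. The maximization replaces the independence of branches on which those arguments depend. Our other tools are standard: the Gibbs variational principle, Doob transforms, and summation by parts on networks (see \cite{LP}). The transience proof refines the exponential weight function used in \cite{HJJ1}. All proofs are self-contained.

We do not settle the one-per-site model in degree four, and we treat only deterministic numbers of frogs. In particular, we prove the deterministic counterpart of the recurrence half of Hermon's conjecture rather than its Poisson form. Section~\ref{sec:conj} discusses both limitations.

\section{Recurrence with $\Delta-2$ frogs per site}\label{sec:small}

We begin with two lemmas that hold on networks and will be used again in Section~\ref{sec:network}. Lemma~\ref{lem:all} reduces recurrence to showing that $A=V$, and Lemma~\ref{lem:cost} measures the cost of avoiding a set of edges. We then define the reward and choose the best set~$E$. Lemma~\ref{lem:hedge} records what its optimality implies. Lemma~\ref{lem:local} is a deterministic inequality at a single vertex, and summing it over the graph proves the theorem.

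\subsection{The visited set}

Assign every frog an independent infinite random walk path in advance. Then $A$ is the smallest set that contains $o$ and contains the path of every frog starting in it.

\begin{lemma}\label{lem:all}
Suppose that the network is complete and that $\eta(x)\geq\deg(x)/3$ for all~$x$. If $A=V$ almost surely, then the model is almost surely recurrent.
\end{lemma}

\begin{proof}
We may assume that a single random walk is transient. Let $v(z)$ be the probability that a walk from $z$ hits~$o$. The sum $\sum_{z'}c_{zz'}(v(z)-v(z'))$ vanishes for $z\neq o$ and equals some $\kappa>0$ at $z=o$. Let $d_c$ be the path metric with edge lengths $1/c_{xy}$, and for $\epsilon>0$ set $w(z)=(1-\epsilon d_c(o,z))_+$. This function has finite support and satisfies $c_{zz'}|w(z)-w(z')|\leq\epsilon$. Summation by parts gives
\[
\kappa=\sum_{\{z,z'\}}c_{zz'}\bigl(w(z)-w(z')\bigr)\bigl(v(z)-v(z')\bigr)\leq\epsilon\sum_z\deg(z)v(z).
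\]
As $\epsilon$ is arbitrary, $\sum_z\eta(z)v(z)=\infty$. By the second Borel--Cantelli lemma, infinitely many of the assigned paths hit~$o$. When $A=V$, all of them are used.
\end{proof}

For a finite set $E$ of undirected edges, let $N_E$ be the event that no frog starting in $A$ ever crosses an edge of~$E$. Let $h_E(z)$ be the probability that a single walk from $z$ never crosses an edge of~$E$. On $N_E$ we almost surely have $h_E>0$ throughout~$A$, because every vertex holds a frog. We will often use the fact that an edge with an endpoint outside $A$ is never crossed.

\begin{lemma}\label{lem:cost}
For every finite set $E$ of edges,
\[
\E\Bigl[\one_{N_E}\prod_{z\in A}h_E(z)^{-\eta(z)}\Bigr]\leq1.
\]
\end{lemma}

\begin{proof}
Let $Y_z=h_E(z)^{-\eta(z)}$ if $h_E(z)>0$ and none of the paths starting at $z$ crosses~$E$. Otherwise let $Y_z=0$. Then $\E Y_z\leq1$.

Fix an enumeration of $V$ and reveal the paths one starting vertex at a time. Begin with $z_1=o$. Let $z_{n+1}$ be the first vertex in the enumeration that lies on a revealed path and has not yet been chosen. This procedure lists exactly the vertices of~$A$. The paths from $z_{n+1}$ are independent of those revealed earlier, so $Y_{z_1}\cdots Y_{z_n}$ is a nonnegative supermartingale with mean at most one. On $N_E$ it increases to the product in the statement. Now apply Fatou's lemma.
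\end{proof}

\subsection{The most profitable set of edges}

For the rest of this section, $G$ is unweighted with maximum degree at most~$\Delta$, and every vertex has $\eta=\Delta-2$ frogs. Fix a vertex $y$ and a number $K_0>1$. Using the graph distance, define
\[
K(z)=\bigl(K_0-\tfrac18\operatorname{dist}(y,z)\bigr)_+,\qquad L(z)=\max\bigl(1,\tfrac87K(z)\bigr),
\]
and let $D$ be the finite set where $K>0$. A visited vertex $z$ that meets $j$ edges of $E$ earns the reward
\[
r_z(j)=\begin{cases}
j\log L(z)&\text{if }j\leq\eta,\\
\eta\log L(z)+\log\min(L(z),4)&\text{if }j>\eta.
\end{cases}
\]
This is nonnegative and nondecreasing in $j$, and it vanishes for $z\notin D$. Let $j_E(z)$ be the number of edges of $E$ at~$z$, and set
\[
R_E=\sum_{z\in A}r_z(j_E(z)),\qquad Z(E)=\E\bigl[\one_{N_E}e^{R_E}\bigr].
\]
The empty set has $Z=1$. Our goal is to show that nothing does better.

\begin{prop}\label{prop:Z}
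If every edge of $E$ has an endpoint in $D$, then $Z(E)\leq1$.
\end{prop}

There are finitely many such sets. From now on, let $E$ be one that maximizes~$Z$. Let $\Q$ be the probability measure with density $\one_{N_E}e^{R_E}/Z(E)$, and put
\[
p(z)=\Q[z\in A].
\]
Write $h=h_E$ and $j=j_E$. Write $z\sim_Ez'$ if $\{z,z'\}$ is an edge that is not in~$E$, and let $n(z)=\deg(z)-j(z)$ be the number of such edges at~$z$. If $p(z)>0$, then $h(z)>0$ and hence $n(z)\geq1$. For such $z$, define
\[
q(z)=\begin{cases}
0&\text{if }n(z)=1,\\
1/L(z)&\text{if }n(z)\geq2\text{ and }j(z)<\eta,\\
1/\min(L(z),4)&\text{if }n(z)\geq2\text{ and }j(z)=\eta.
\end{cases}
\]
These cases are exhaustive, since $n(z)+j(z)\leq\eta+2$.

\begin{lemma}\label{lem:hedge}
If $z\in D$, $p(z)>0$, and $z\sim_Ez'$, then $p(z')\geq(1-q(z))p(z)$.
\end{lemma}

\begin{proof}
It suffices to show that $\Q[z\in A,\,z'\notin A]\leq q(z)p(z)$. Suppose first that $n(z)=1$. On $N_E\cap\{z\in A\}$, the frogs at $z$ must take their first step to~$z'$, so this probability is zero.

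Now suppose that $n(z)\geq2$, and let $E'$ be $E$ with the edge $\{z,z'\}$ added. Whenever $z$ or $z'$ is outside~$A$, the events $N_E$ and $N_{E'}$ agree. We always have $R_{E'}\geq R_E$, and when $z\in A$,
\[
R_{E'}-R_E\geq r_z(j(z)+1)-r_z(j(z))=-\log q(z).
\]
Since $E$ is a maximizer,
\[
1\geq\frac{Z(E')}{Z(E)}\geq\Q[z\notin A]+\frac{1}{q(z)}\Q[z\in A,\,z'\notin A].\qedhere
\]
\end{proof}

\subsection{A local inequality}

Conditioning on the first step of the walk shows that
\begin{equation}\label{eq:harmonic}
\sum_{z'\sim_Ez}\bigl(h(z')-h(z)\bigr)=j(z)h(z).
\end{equation}
We think of $h$ as a voltage and of $E$ as a source of current. The total current leaving $z$ is
\[
U(z)=\sum_{z'\sim_Ez}\bigl(h(z')-h(z)\bigr)_+.
\]
Let $u=1-h$ be the probability of crossing~$E$.

\begin{lemma}\label{lem:U}
For every vertex $z$,
\[
U(z)\leq\eta\min\bigl(u(z),2h(z)\bigr)\leq\tfrac23\eta.
\]
\end{lemma}

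\begin{proof}
Let $\rho$ be the largest number in $[0,1]$ such that $u(z')\geq\rho u(z)$ whenever $z\sim_Ez'$. For any such pair,
\[
\deg(z')u(z')=j(z')+\sum_{x\sim_Ez'}u(x)\geq u(z)+(\deg(z')-1)\rho u(z').
\]
Hence $u(z)\leq(\Delta-(\Delta-1)\rho)u(z')$. By the choice of $\rho$, we get $\rho(\Delta-(\Delta-1)\rho)\geq1$. This is the same as $((\Delta-1)\rho-1)(1-\rho)\geq0$, so $\rho\geq1/(\Delta-1)$.

It follows that each term on the left of \eqref{eq:harmonic} is at most $u(z)(\Delta-2)/(\Delta-1)$. At most $\Delta-1$ of the terms are positive, because they sum to zero if $j(z)=0$, while $n(z)\leq\Delta-1$ if $j(z)\geq1$. Thus $U(z)\leq\eta u(z)$.

If $U(z)>0$, then at most $n(z)-1$ of the terms are negative, and each is at least $-h(z)$. So \eqref{eq:harmonic} gives
\[
U(z)\leq(j(z)+n(z)-1)h(z)\leq(\eta+1)h(z)\leq2\eta h(z).
\]
Finally, $\min(1-h,2h)\leq2/3$.
\end{proof}

The next lemma is the budget of a single vertex. On the left are the cost paid by its frogs and the value of the current created there, priced at $K$ per unit. On the right are its reward and the value lost as current leaves it.

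\begin{lemma}\label{lem:local}
Let $z\in D$ with $p(z)>0$. With all functions evaluated at~$z$,
\begin{equation}\label{eq:local}
-\eta\log h+jKh\geq r_z(j)+\bigl(Kq+\tfrac18\bigr)U.
\end{equation}
\end{lemma}

\begin{proof}
If $K\leq7/8$, then $r_z(j)=0$ and $Kq+1/8\leq1$. The claim follows from $-\eta\log h\geq\eta u\geq U$.

Assume that $K>7/8$, so that $K=7L/8$. We will use Lemma~\ref{lem:U}, the inequality
\begin{equation}\label{eq:legendre}
-\log h+th\geq1+\log t\qquad(t>0),
\end{equation}
and the values $1+\log(7/8)=0.866\ldots$ and $1+\log(7/16)=0.173\ldots$. There are three cases.
\begin{itemize}
\item Suppose that $j\leq\eta$ and $Kq\leq7/8$. By \eqref{eq:legendre} with $t=K$, the left side of \eqref{eq:local} is
\[
j(-\log h+Kh)-(\eta-j)\log h\geq j\log L+\tfrac23j+(\eta-j)u\geq r_z(j)+U.
\]
This suffices, as $Kq+1/8\leq1$.

\item Suppose that $j\leq\eta$ and $Kq>7/8$. By the definition of $q$, we must have $j=\eta$ and $q=1/4$. Then $KqU\leq\eta Kh/2$. By \eqref{eq:legendre} with $t=K/2$,
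\[
-\eta\log h+jKh-KqU\geq\eta\bigl(\log L+1+\log\tfrac7{16}\bigr)\geq r_z(j)+\tfrac18\eta\geq r_z(j)+\tfrac18U.
\]

\item Suppose that $j=\eta+1$. Then $n=1$ and $q=0$. By \eqref{eq:legendre} with $t=(1+1/\eta)K$, the left side of \eqref{eq:local} is at least
\[
\eta\log L+0.866\,\eta+\eta\log(1+1/\eta).
\]
The last term is at least $\log2$, and $0.866\,\eta\geq\log2+\eta/8$. The total is therefore at least $\eta\log L+\log4+\eta/8\geq r_z(j)+U/8$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proving recurrence}

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
Let $F(z)=K(z)p(z)$, and let $D'$ be the finite set where $F>0$. Take $z\in D'$ and $z'\sim_Ez$. Lemma~\ref{lem:hedge} and the bound $K(z')\geq K(z)-1/8$ give
\[
F(z)-F(z')\leq\bigl(K(z)q(z)+\tfrac18\bigr)p(z).
\]
For $z\notin D'$ we have $F(z)-F(z')\leq0$. Multiply \eqref{eq:harmonic} by $F(z)$, sum over $z$, and orient each edge in the direction of increasing~$h$. This yields
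\begin{align*}
\sum_{z\in D'}p(z)j(z)K(z)h(z)
&=\sum_z\sum_{z'\sim_Ez}\bigl(h(z')-h(z)\bigr)_+\bigl(F(z)-F(z')\bigr)\\
&\leq\sum_{z\in D'}p(z)\bigl(K(z)q(z)+\tfrac18\bigr)U(z).
\end{align*}
Now multiply \eqref{eq:local} by $p(z)$ and sum over~$D'$. By the last display, we obtain
\[
-\eta\sum_{z\in D'}p(z)\log h(z)\geq\sum_{z\in D'}p(z)r_z(j(z)).
\]
With $C=-\eta\sum_{z\in A\cap D'}\log h(z)$, this says that $\E_\Q C\geq\E_\Q R_E$. By Lemma~\ref{lem:cost} and Jensen's inequality,
\[
1\geq\E\bigl[\one_{N_E}e^C\bigr]=Z(E)\,\E_\Q\bigl[e^{C-R_E}\bigr]\geq Z(E).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $y'$ be a neighbor of $y$, and apply Proposition~\ref{prop:Z} to the set consisting of the single edge $\{y,y'\}$. Since $r_y(1)=\log(8K_0/7)$, we get
\[
\tfrac87K_0\,\P[y\in A,\,y'\notin A]\leq1.
\]
The number $K_0$ can be taken arbitrarily large, so this probability is zero. The same is true for every pair of neighbors, and $G$ is connected. Hence $A=V$ almost surely, and Lemma~\ref{lem:all} applies.
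\end{proof}

\section{Recurrence above $\Delta/e$}\label{sec:network}

In Section~\ref{sec:small}, each forbidden edge earned its own reward, which was matched against the cost paid by one frog. This is why about $\Delta$ frogs per site were needed. To reach $\Delta/e$, we make two changes. The payoff becomes a power of a single total mass. We also maximize over the function $h$ as well as over~$E$, which lets the cost of Lemma~\ref{lem:cost} be collected gradually.

Throughout this section, assume the hypotheses of Theorem~\ref{thm:network}. We may also assume that a single random walk on the network is transient, since otherwise there is nothing to prove.

\subsection{States and their payoffs}

Fix a vertex $y$ and a number $\tau>0$. Put
\[
\epsilon=\frac{\delta\tau}{2k},\qquad w(z)=\bigl(1-\epsilon d_c(y,z)\bigr)_+,
\]
where $d_c$ is the metric from the proof of Lemma~\ref{lem:all}. By completeness, the set $D$ where $w>0$ is finite. Also, $c_{zz'}|w(z)-w(z')|\leq\epsilon$ on every edge.

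A \emph{state} is a pair $(E,h)$ with the following properties. Every edge of $E$ has an endpoint in~$D$. The function $h\colon V\to[0,1]$ equals $1$ outside~$D$. Finally,
\begin{equation}\label{eq:mu}
\mu(z):=c(z)h(z)-\sum_{z'\sim_Ez}c_{zz'}h(z')\geq0\qquad\text{for all }z.
\end{equation}
Define the \emph{mass} and the \emph{payoff} of a state by
\[
T=\tau+\sum_{z\in A}w(z)h(z)\mu(z),\qquad
Z(E,h)=\E\Bigl[\one_{N_E}\,T^k\prod_{z\in A}h(z)^{-\eta(z)}\Bigr].
\]

\begin{lemma}\label{lem:max}
Every state satisfies $h\geq h_E$, and some state maximizes~$Z$.
\end{lemma}

\begin{proof}
Let $X_n$ be a random walk from~$z$. By \eqref{eq:mu}, the process that equals $h(X_n)$ until the walk crosses $E$ and equals zero afterwards is a bounded supermartingale. The walk eventually leaves $D$ for good, so the limit of this process is the indicator that $E$ is never crossed. Hence $h(z)\geq h_E(z)$.

There are finitely many choices of $E$. For each, the admissible functions $h$ form a compact subset of $[0,1]^D$. The payoff is a finite sum over the possible values of $A\cap D$. In the terms with positive probability, $h\geq h_E>0$ on $A\cap D$. So $Z$ is finite and continuous in~$h$.
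\end{proof}

Let $(E,h)$ be a maximizing state. Its payoff is positive, since the state with $E$ empty and $h\equiv1$ has payoff~$\tau^k$. Let $\Q$ be the probability measure whose density is proportional to the integrand of $Z(E,h)$, and again put $p(z)=\Q[z\in A]$. For $z\sim_Ez'$, write
\[
b(z,z')=w(z)c_{zz'}h(z)h(z').
\]

\subsection{Two perturbations}

We compare the maximizer with two nearby states. Forbidding another edge produces the constant~$\gamma_k$.

\begin{lemma}\label{lem:forbid}
If $z\in D$ and $z\sim_Ez'$, then
\[
\E_\Q\Bigl[\frac{k\,b(z,z')}{T};\ z\in A,\ z'\notin A\Bigr]\leq\gamma_kp(z).
\]
\end{lemma}

\begin{proof}
Add $\{z,z'\}$ to $E$ and keep~$h$. This increases $\mu(z)$ by $c_{zz'}h(z')$ and $\mu(z')$ by $c_{zz'}h(z)$. We therefore obtain a state, and its mass is at least~$T$. If $z\in A$, its mass is at least $T+b(z,z')$. The new edge is uncrossed whenever $z$ or $z'$ is outside~$A$. By maximality,
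\[
1\geq\Q[z\notin A]+\E_\Q\Bigl[\Bigl(1+\frac{b(z,z')}{T}\Bigr)^k;\ z\in A,\ z'\notin A\Bigr].
\]
The minimum of $(1+t)^k/t$ over $t>0$ is attained at $t=1/(k-1)$ and equals $k/\gamma_k$. Thus $(1+t)^k\geq kt/\gamma_k$ for all $t\geq0$, and the lemma follows.
\end{proof}

Lowering $h$ at one vertex collects more of the cost paid by the frogs there. It also pushes mass to the neighbors, where the mass is lost if they are unvisited. The next proof shows that the gain exceeds the loss.

\begin{lemma}\label{lem:lower}
If $z\in D$ and $p(z)>0$, then $\mu(z)=0$.
\end{lemma}

\begin{proof}
Suppose that $\mu(z)>0$. Replace $h(z)$ by $(1-s)h(z)$, leaving everything else unchanged. This decreases $\mu(z)$ by $sc(z)h(z)$, and it increases $\mu(z')$ by $sc_{zz'}h(z)$ for each $z'\sim_Ez$. For small $s\geq0$ we obtain a state. Call its mass~$T_s$.

If $z\notin A$, then $T_s\geq T$ and the product in the payoff is unchanged. If $z\in A$, the product is multiplied by $(1-s)^{-\eta(z)}$. By maximality,
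\[
\E_\Q\bigl[(1-s)^{-\eta(z)}(T_s/T)^k;\ z\in A\bigr]\leq p(z),
\]
with equality at $s=0$. The expectation is a finite sum, so we may differentiate it. Writing $T'$ for the derivative of $T_s$ at $s=0$, we get
\begin{equation}\label{eq:first}
\eta(z)p(z)\leq\E_\Q\Bigl[\frac{-kT'}{T};\ z\in A\Bigr].
\end{equation}

On the event $z\in A$, we compute $T'$ and then eliminate $c(z)h(z)$ using \eqref{eq:mu}:
\begin{align*}
-T'&=w(z)h(z)\bigl(\mu(z)+c(z)h(z)\bigr)-\sum_{z'\sim_Ez,\ z'\in A}w(z')c_{zz'}h(z)h(z')\\
&=2w(z)h(z)\mu(z)+\sum_{z'\sim_Ez}c_{zz'}h(z)h(z')\bigl(w(z)-w(z')\one\{z'\in A\}\bigr)\\
&\leq2T+\sum_{z'\sim_Ez,\ z'\notin A}b(z,z')+\epsilon\deg(z).
\end{align*}
Insert this into \eqref{eq:first}. Using Lemma~\ref{lem:forbid} for the middle term and $T\geq\tau$ for the last, we find that
\[
\eta(z)\leq2k+\gamma_k\deg(z)+\frac{k\epsilon}{\tau}\deg(z)=2k+\Bigl(\gamma_k+\frac\delta2\Bigr)\deg(z).
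\]
This contradicts the hypothesis of Theorem~\ref{thm:network}.
\end{proof}

\subsection{Proving recurrence}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
By Lemma~\ref{lem:lower}, the maximizing state has $T=\tau$ almost surely on~$N_E$. Since $h\geq h_E$, Lemma~\ref{lem:cost} shows that its payoff is at most~$\tau^k$. So every state has payoff at most~$\tau^k$.

Let $y'$ be a neighbor of $y$. Consider the state in which $h\equiv1$ and the only forbidden edge is $\{y,y'\}$. Its mass is at least $c_{yy'}$ when $y\in A$. Therefore
\[
c_{yy'}^k\,\P[y\in A,\,y'\notin A]\leq\tau^k.
\]
Letting $\tau\to0$ shows that this probability is zero. As before, it follows that $A=V$ almost surely. Since $\gamma_k>1/e>1/3$, Lemma~\ref{lem:all} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}~(\ref{part:rec})]
Let $m=\frac12\sqrt{\Delta/e}$ and $k=m+1$. The classical inequality $(1+1/m)^{m+1/2}>e$ gives
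\[
\gamma_k=(1+1/m)^{-m}<\frac1e\Bigl(1+\frac1{2m}\Bigr).
\]
Hence $2k+\gamma_k\Delta<\Delta/e+2\sqrt{\Delta/e}+2\leq\eta$, and Theorem~\ref{thm:network} applies with a small enough~$\delta$.
\end{proof}

\begin{remark}\label{rem:complete}
Let $d\geq2$, and give the edges between levels $i$ and $i+1$ of $\TT_d$ the conductance~$c_i$. This network is complete exactly when $\sum_i1/c_i=\infty$. If the sum is finite, then a walk from level $n$ hits the root with probability proportional to $\sum_{i\geq n}(c_id^{i+1})^{-1}$. These probabilities have a finite sum over all vertices. With any constant number of frogs per site, only finitely many frogs would reach the root even if all of them woke. So on these networks, a recurrent phase exists if and only if the network is complete.
\end{remark}

\section{Transience below $\Delta/e$}\label{sec:transience}

The transience proofs in \cite{HJJ1} give a frog at level $n$ the weight $\alpha^n$ and compare the model with a branching random walk. To obtain the constant $1/e$, we must use the fact that each child of a vertex can be woken only once. We do this by giving every visited vertex a reserve of weight, which is spent as its children wake.

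\begin{proof}[Proof of Theorem~\ref{thm:sharp}~(\ref{part:trans})]
Let $d=\Delta-1\geq11$ and $s=\Delta/e$. Define
\[
\alpha=\frac1{\Delta-s-2},\qquad\varphi(n)=\sum_{i=1}^{d-n}\Bigl(1-\frac si\Bigr)_+\quad(0\leq n\leq d).
\]
The inequality $d\alpha<2$ is equivalent to $d(1-2/e)>2+2/e$, which holds for $d\geq11$. Also,
\[
\varphi(0)\leq\int_s^\Delta\Bigl(1-\frac st\Bigr)\,dt=\Delta-2s.
\]
Since $\eta\leq s-2$, it follows that $\alpha(\eta+\varphi(0))\leq1$.

In each unit of time finitely many frogs move, and we carry out their moves one at a time. Let $|v|$ be the level of~$v$, and let $n(v)$ be the number of its children visited so far. Set
\[
W=\sum_{\text{awake frogs }f}\alpha^{|\text{position of }f|}+\sum_{\text{visited }v}\alpha^{|v|}\varphi(n(v)).
\]
Consider a move from a vertex $v$ with $n(v)=n$. If it reaches one of the $d-n$ unvisited children, then, apart from the change in the moving frog's own weight, $W$ changes by
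\[
\alpha^{|v|}\Bigl(\alpha(\eta+\varphi(0))-\Bigl(1-\frac s{d-n}\Bigr)_+\Bigr)\leq\alpha^{|v|}\frac s{d-n}.
\]
So when $v\neq o$, the expected change in $W$ is at most
\[
\alpha^{|v|}\Bigl(\frac{\alpha^{-1}+d\alpha}\Delta-1+\frac s\Delta\Bigr)=\alpha^{|v|}\,\frac{d\alpha-2}\Delta<0.
\]
When $v=o$, it is at most
\[
\alpha-1+\frac sd<\frac2{11}-1+\frac{12}{11e}<-\frac25.
\]
As $W$ is nonnegative, the expected number of moves from the root is at most $5/2$ times the initial value of~$W$. The model is therefore almost surely transient.
\end{proof}

\section{Conjectures}\label{sec:conj}

Theorem~\ref{thm:small} and the transience theorem of \cite{HJJ1} show that one frog per site is always enough in degree three and is not always enough in degree six. We expect the boundary to be where \cite{HJJ1} predicts it for trees.

\begin{conjecture}
The frog model with one frog per site is almost surely recurrent on every graph of maximum degree four.
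\end{conjecture}

This would include the conjectured recurrence of~$\TT_3$. The proof in Section~\ref{sec:small} never uses the fact that a visited vertex was reached from one of its neighbors. In effect it treats every vertex as if it might be the root, and this loss appears to be too large in degree four.

The term $2\sqrt{\Delta/e}$ in Theorem~\ref{thm:sharp} comes from balancing $2k$ against $(\gamma_k-1/e)\Delta$, and we doubt that it is needed.

\begin{question}
Is $\eta_*(\Delta)=\Delta/e+O(1)$? Does recurrence on the $\Delta$-regular tree imply recurrence, with the same number of frogs per site, on every graph of maximum degree~$\Delta$?
\end{question}

Our recurrence theorems extend by monotonicity to random configurations that satisfy the stated lower bounds at every vertex. They do not cover Poisson configurations. In Lemma~\ref{lem:cost}, the cost $-\eta\log h$ of a vertex would become $\lambda(1-h)$ for Poisson frogs of mean~$\lambda$. This stays bounded as $h\to0$, whereas both proofs use the divergence of the logarithm.

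\begin{question}
Is the frog model with independent Poisson numbers of frogs of mean $(1/e+o(1))\Delta$ recurrent on every graph of maximum degree~$\Delta$?
\end{question}

\end{document}
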